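\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Lattice Points in Almost Every Translate of a Convex Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal exponent in the lattice point problem for almost every translate of a $C^2$ convex body of positive curvature: it is $3/5$ in the plane and $6/5$ in space. For smooth bodies in dimension $n\ge4$ it lies between $\frac n2-\frac2{n+1}$ and $\frac n2-\frac n{n^2+1}$.
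\end{abstract}

\setcounter{tocdepth}{2}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction}

Let $n\ge2$. By a $C^k_+$ body we mean a compact convex set $K\subset\R^n$, with the origin in its interior, whose boundary is a $C^k$ hypersurface of positive Gaussian curvature. For $R>0$ and $x\in\T^n=\R^n/\Z^n$, its lattice point remainder is
\[
\Delta_K(R,x)=\#\big((\Z^n+x)\cap RK\big)-R^n\vol(K).
\]

In the classical problem $x$ is fixed and $R\to\infty$. Hardy \cite{Ha} conjectured that the remainder of the disc is $O(R^{1/2+\eps})$. Van der Corput \cite{vdC} proved $O(R^{2/3})$ for planar $C^2_+$ bodies, and the curves of Jarn\'ik \cite{Ja} show that no estimate depending only on curvature bounds can do better. Under stronger smoothness assumptions, Huxley \cite{Hu1} obtained the exponent $131/208=0.6298\ldots$, which Li and Yang \cite{LY} lowered to $0.6289\ldots$ for the centred disc. For smooth bodies in $\R^n$, Hlawka \cite{Hl} obtained $n(n-1)/(n+1)$. When $n=3$ this was improved to $231/158$ by Guo \cite{Gu}, and to $55/42$ for the centred ball by Bellotti and Kerr \cite{BK}.

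In the metric problem $x$ is chosen at random. Kendall \cite{Ke} observed that Parseval's identity then gives the conjectured order of magnitude. For smooth $K$, his argument shows that
\begin{equation}\label{kendall}
\int_{\T^n}|\Delta_K(R,x)|^2\,dx\ll R^{n-1}.
\end{equation}
Hence, along any fixed lacunary sequence of radii, almost every $x$ satisfies
\begin{equation}\label{hardy}
\Delta_K(R,x)=O_{x,\eps}\big(R^{\frac{n-1}2+\eps}\big).
\end{equation}
Higher moments have been studied by Huxley \cite{Hu2} and by Brandolini, Colzani, Gigante and Travaglini \cite{BCGT}, and with an additional average over $R$ by Colzani, Gariboldi and Gigante \cite{CGG}. A recent survey of the randomized problem is \cite{Sch}.

These mean values leave open whether almost every $x$ satisfies \eqref{hardy} for \emph{all} large $R$, and if not, what the correct exponent is. Combining Parseval's identity with Sobolev's inequality in $R$ gives only the exponent $n/2$. For $n=2,3$ this is weaker than the estimates quoted above.

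In this paper we answer both questions for $C^2_+$ bodies in dimensions two and three. Put
\[
\alpha_n=\frac{n(n^2-1)}{2(n^2+1)}=\frac n2-\frac n{n^2+1},\qquad p=\frac{2(n+1)}{n-1},
\]
so that $\alpha_2=3/5$ and $\alpha_3=6/5$.

\begin{thm}\label{upper}
Let $K\subset\R^n$ be a $C^2_+$ body if $n=2,3$, and a $C^\infty_+$ body if $n\ge4$. Then for almost every $x\in\T^n$ and every $\eps>0$,
\[
\Delta_K(R,x)=O_{K,x,\eps}(R^{\alpha_n+\eps})
\]
as $R\to\infty$. More precisely, for $X\ge2$,
\begin{equation}\label{maximal}
\Big\|\sup_{X\le R\le2X}|\Delta_K(R,\cdot)|\Big\|_{L^p(\T^n)}\ll_{K,\eps}X^{\alpha_n+\eps}.
\end{equation}
\end{thm}

In the opposite direction, write
\[
\alpha(K,x)=\limsup_{R\to\infty}\frac{\log|\Delta_K(R,x)|}{\log R}.
\]

\begin{thm}\label{lower}
\begin{enumerate}
\item For all integers $n,k\ge2$ there is a $C^k_+$ body $K\subset\R^n$ such that, for every $x\in\T^n$,
\[
\alpha(K,x)\ge\alpha_{n,k}:=\frac{n-1}2+\frac{(n-1)^2}{2\big((n-1)^2+kn\big)}.
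\]
\item Let $n\ge4$, and let $B_a$ be the unit ball with centre $a$. For almost every $a$ with $|a|<1$ and almost every $x\in\T^n$,
\[
\alpha(B_a,x)\ge\frac n2-\frac2{n+1}.
\]
\end{enumerate}
\end{thm}

Thus the almost everywhere estimate \eqref{hardy} fails in every dimension for bodies of any finite smoothness. For $n\ge4$ it fails even for a ball dilated about a typical interior point. Since $\alpha_{n,2}=\alpha_n$, the two theorems meet in low dimensions.

\begin{cor}
The least exponent $\alpha$ such that every $C^2_+$ body satisfies $\Delta_K(R,x)=O(R^{\alpha+\eps})$, for almost every $x$ and all $\eps>0$, is $3/5$ when $n=2$ and $6/5$ when $n=3$.
\end{cor}

\begin{rem}
Theorem \ref{upper} gives $O(R^{3/5+\eps})$ in the circle problem and $O(R^{6/5+\eps})$ in the sphere problem, for almost every centre. We do not claim that these bounds are optimal for the disc or the ball. For the class of $C^\infty_+$ bodies we do not determine the optimal exponent. When $n\ge4$ it lies between $\frac n2-\frac2{n+1}$ and $\frac n2-\frac n{n^2+1}$.
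\end{rem}

\subsection{Strategy for proof of Theorems \ref{upper} and \ref{lower}}

The Fourier expansion in $x$ divides the remainder, for $R\asymp X$, into sums which are essentially
\[
X^{\frac{n-1}2}N^{-\frac{n+1}2}\sum_{\xi\in\Z^n,\ |\xi|\asymp N}e\big(\xi\cdot x-Rh(\xi)\big),
\]
where $h$ is the support function of $K$. As a function of $(x,R)$, such a sum has its spectrum on a cone. We estimate it trivially for $N\le N_0=X^{(n-1)/(n^2+1)}$, and by the decoupling theorem of Bourgain and Demeter \cite{BD} for larger $N$. For other uses of decoupling together with lattice point counts in caps, see \cite{DG}.

Two further points are needed. A $C^2$ boundary spreads the spectrum away from the cone, and we limit the spread by smoothing $K$ as much as the permitted error allows. For very large $N$ and smooth $K$, we stop decoupling at sectors which correspond to caps of $RK$ of volume about one, and use Poisson summation there. This is carried out in Sections 3 and 4.

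The two estimates agree at $N=N_0$, which tells us how to build an extremal body. As in Jarn\'ik's construction, we adapt the boundary to the rational directions, so that at a radius $R_0$ nearly all the terms are in phase near one point $a\in\T^n$. At the radius $jR_0$ they are then in phase near $ja$, and these points sweep out the torus. A moving peak is used in a similar way in Bourgain's example for the Schr\"odinger maximal function \cite{Bo}. The lower bounds are proved in Section 5.

\section{Exponential Sums on a Cone}

This section fixes the notation and collects the estimates on which Theorem \ref{upper} rests. We write $e(t)=e^{2\pi it}$ and $\widehat f(\eta)=\int f(y)e(-y\cdot\eta)\,dy$. Frequencies are written $\xi=(\xi',q)\in\R^{n-1}\times\R$. The letter $C$ denotes a fixed constant, not always the same. Implied constants may depend on $n$, $K$, $C$ and $\eps$.

The support function $h(\xi)=h_K(\xi)=\max_{y\in K}y\cdot\xi$ of a $C^k_+$ body is $C^k$ away from the origin. Its Hessian at $\xi$ is positive semidefinite with kernel $\R\xi$ (see Section 2.5 of \cite{Sn}). Hence
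\[
\varphi(\omega)=h(\omega,1),\qquad\omega\in\R^{n-1},
\]
has positive definite Hessian. For $0<b\le1$ put $\Omega_b=\{\omega\in b\Z^{n-1}:|\omega|\le C\}$. We also fix a real Schwartz function $w$ with $w\ge1$ on $[-3,3]$ and $\widehat w$ supported in $[-1,1]$.

\subsection{Decoupling and a Maximal Inequality}

For $\omega\in\Omega_b$, let $\Gamma(\omega,b)$ be the set of $(\xi',q,\lambda)\in\R^{n+1}$ such that
\[
C^{-1}\le q\le C,\qquad|\xi'/q-\omega|\le Cb,\qquad|\lambda-q\varphi(\xi'/q)|\le Cb^2.
\]

\begin{prop}\label{dec}
Let $\varphi$ be a $C^2$ function with positive definite Hessian. If $f_\omega\in L^p(\R^{n+1})$ has Fourier support in $\Gamma(\omega,b)$ for each $\omega\in\Omega_b$, then
\[
\Big\|\sum_\omega f_\omega\Big\|_p\ll_{\varphi,\eps}b^{-\eps}\Big(\sum_\omega\|f_\omega\|_p^2\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
When $\varphi$ is a quadratic form, the cone is a linear image of the light cone, and the assertion is Theorem 1.2 of \cite{BD}. The constant is uniform over compact sets of positive definite forms. We pass to $C^2$ functions by the iteration of Pramanik and Seeger \cite{PS}.

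Fix a large integer $k$. Uniformly for bounded $\omega_0$ and $z$ we have
\[
\varphi(\omega_0+rz)=\varphi(\omega_0)+r\nabla\varphi(\omega_0)\cdot z+r^2\big(Q_{\omega_0}(z)+o(1)\big)\qquad(r\to0),
\]
where $Q_{\omega_0}$ lies in a compact set of positive definite forms. Choose $r_0=r_0(k)$ so that the $o(1)$ is at most $k^{-2}$ for $r\le r_0$.

Let $r=k^jb\le r_0$ with $j\ge1$. Consider a half-open cube of side $r$ with corner $\omega_0$, and group the $f_\omega$ belonging to it according to its subcubes of side $r/k$. The linear map
\[
(\xi',q,\lambda)\longmapsto\Big(\frac{\xi'-q\omega_0}r,\ q,\ \frac{\lambda-q\varphi(\omega_0)-\nabla\varphi(\omega_0)\cdot(\xi'-q\omega_0)}{r^2}\Big)
\]
takes the Fourier supports of these groups into sets $\Gamma(\cdot,1/k)$ for the form $Q_{\omega_0}$, with a constant $C$ independent of $k$ and $r$. So the cube decouples into its subcubes at a cost $C_\eps k^\eps$. This is at most $k^{2\eps}$ when $k$ is large.

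Start from the largest such $r$, where there are $O_k(1)$ cubes and we use Cauchy's inequality, and descend to side $b$. The total cost is $O_k(b^{-2\eps})$. If there is no such $r$, then $b\gg_k1$ and the assertion is trivial.
\end{proof}

\begin{dfn}
Let $N\ge1$. A \emph{wave of frequency $N$ and width $b$} is a finite sum
\[
u(R,x)=\sum_{\xi\in\Z^n}G_\xi(R)e(\xi\cdot x),\qquad(R,x)\in\R\times\T^n,
\]
over frequencies with $q\asymp N$ and $|\xi'|\ll N$, in which each $G_\xi$ is a polynomial times $\int e(-R\lambda)\,d\mu_\xi(\lambda)$. Here $\mu_\xi$ is a finite complex measure supported where $|\lambda-h(\xi)|\ll Nb^2$. We write
\[
\|u\|_*=\Big\|\sup_{X/2\le R\le3X}|u(R,\cdot)|\Big\|_{L^p(\T^n)}.
\]
\end{dfn}

\begin{prop}\label{max}
Suppose that $XNb^2\ge1$. For $\omega\in\Omega_b$, let $u_\omega$ be a wave of frequency $N$ and width $b$ whose frequencies satisfy $|\xi'/q-\omega|\ll b$. Assume that
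\[
\|u_\omega(R,\cdot)\|_{L^p(\T^n)}\le U_\omega(1+|R|/X)^C\qquad\text{for all }R\in\R.
\]
Then
\[
\Big\|\sum_\omega u_\omega\Big\|_*\ll b^{-\eps}(XN)^{1/p}\Big(\sum_\omega U_\omega^2\Big)^{1/2}.
\]
\end{prop}

\begin{proof}
Put $u=\sum u_\omega$ and consider the functions
\[
w(R/X)\,u_\omega(R,x)\prod_{i=1}^nw(x_i/\Lambda)
\]
on $\R^{n+1}$. We have $1/X\le Nb^2$. So for large $\Lambda$ they satisfy the hypothesis of Proposition \ref{dec}, after a dilation by $N$ and the reflection $R\mapsto-R$. Dividing the resulting inequality by $\Lambda^{n/p}$ and letting $\Lambda\to\infty$, we obtain
\[
\|w(R/X)u\|_{L^p(\R\times\T^n)}\ll b^{-\eps}X^{1/p}\Big(\sum_\omega U_\omega^2\Big)^{1/2}.
\]
For fixed $x$, the function $w(R/X)u(R,x)$ has spectrum in $[-CN,CN]$. By Bernstein's inequality its supremum is $O(N^{1/p})$ times its $L^p(\R)$ norm. Taking the $L^p$ norm in $x$ finishes the proof.
\end{proof}

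\subsection{Lattice Points in Thin Boxes}

For $M\ge1$ and $\omega\in\Omega_b$, define
\[
V_\omega(M,b)=\#\{(\xi',q)\in\Z^n:|q|\le CM,\ |\xi'-q\omega|\le CMb\}.
\]
The next lemma is a form of the overlap estimate of metric Diophantine approximation; compare \cite{Sc}.

\begin{lem}\label{box}
If $m=M^nb^{n-1}\ge1$, then
\[
\sum_{\omega\in\Omega_b}V_\omega(M,b)^2\ll b^{1-n}m^2\log2M.
\]
\end{lem}

\begin{proof}
If $Mb\ge1$, then $V_\omega\ll m$ for every $\omega$. Suppose that $Mb<1$, and let $\|\cdot\|$ denote distance to the nearest integer. With a suitable $\delta\asymp Mb$, every $t\in\omega+[0,b)^{n-1}$ satisfies
\[
V_\omega\ll1+\#\{1\le q\le CM:\|qt_i\|\le\delta\text{ for all }i\}.
\]
The sum in the lemma is therefore
\[
\ll b^{1-n}\Big(1+\sum_{1\le q'\le q\le CM}\mu(q,q')^{n-1}\Big),
\]
where $\mu(q,q')$ is the measure of the set of $t\in[0,1]$ with $\|qt\|\le\delta$ and $\|q't\|\le\delta$.

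If $q$ and $q'$ are coprime, such a $t$ lies within $\delta/q$ of a fraction $a/q$ with $\|aq'/q\|\le2\delta$. There are at most $4\delta q+1$ such residues $a$. Dividing $q$ and $q'$ by their greatest common divisor does not change $\mu$, so in general
\[
\mu(q,q')\ll\delta^2+\delta\gcd(q,q')/q.
\]
Finally, $\sum_{q'\le q}\gcd(q,q')/q$ is at most the number of divisors of $q$, and $M\delta^{n-1}\asymp m$. The double sum is thus $O(m^2+m\log2M)$.
\end{proof}

\section{Fourier Expansion of the Remainder}

\subsection{Fourier Transform of a Convex Body}

The Fourier coefficient of $\Delta_K(R,\cdot)$ at $\xi\ne0$ is $R^n\widehat{\one}_K(R\xi)$, and its constant term vanishes. Let $\mathcal K(\eta)$ be the Gaussian curvature of $\partial K$ at the point with outer normal $\eta/|\eta|$. For a fixed $C^\infty_+$ body, stationary phase (see Section 7.7 of \cite{Ho}) gives, for $|\eta|\ge1$ and any $J\ge1$,
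\begin{equation}\label{expansion}
\widehat{\one}_K(\eta)=\sum_{j<J}\Big(a_j(\eta)e(-h(\eta))+\overline{a_j(-\eta)}\,e(h(-\eta))\Big)+O\big(|\eta|^{-\frac{n+1}2-J}\big).
\end{equation}
Here $a_j$ is smooth and homogeneous of degree $-\frac{n+1}2-j$, and
\[
a_0(\eta)=\frac1{2\pi}\,e\Big(\frac{n+1}8\Big)\mathcal K(\eta)^{-1/2}|\eta|^{-\frac{n+1}2}.
\]
We also need estimates which are uniform over bodies that are smooth only at a small scale.

\begin{dfn}
Let $0<\kappa\le1$. A body $K=\{\rho\le1\}$, with $\rho$ smooth and convex, is \emph{$\kappa$-regular} if on $\partial K$ we have $|\nabla\rho|\asymp1$, all eigenvalues of $D^2\rho$ are $\asymp1$, and $\partial^\gamma\rho\ll_\gamma\kappa^{2-|\gamma|}$ for $|\gamma|\ge2$. The implied constants are fixed throughout any family that we consider.
\end{dfn}

The principal curvatures of such a body are $\asymp1$. Let $\nu$ be its outer unit normal. For a unit vector $\theta$, let $y_\theta$ be the boundary point with normal $\theta$. The depth of a point $y\in\partial K$ in the direction $\theta$ then satisfies
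\begin{equation}\label{depth}
d_\theta(y):=h(\theta)-y\cdot\theta\asymp|\nu(y)-\theta|^2\asymp|y-y_\theta|^2.
\end{equation}
Fix a smooth real function $\chi$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $s>0$ be smaller than a suitable constant. For $\tau\in\R$ and $\eta=|\eta|\theta$, put
\[
J_\theta(\tau)=\int_{\partial K}\chi\Big(\frac{d_\theta(y)}s\Big)(\nu\cdot\theta)\,e(-\tau y\cdot\theta)\,dS(y),
\qquad c_s(\eta)=\frac{i}{2\pi|\eta|}J_\theta(|\eta|).
\]

\begin{prop}\label{ft}
Let $K$ be $\kappa$-regular and let $|\eta|\ge1$.
\begin{enumerate}
\item For every $B>0$,
\[
\widehat{\one}_K(\eta)=c_s(\eta)+\overline{c_s(-\eta)}+O_B\Big(\big(|\eta|\sqrt s\,\min(\kappa,\sqrt s)\big)^{-B}\Big).
\]
\item If $n\le3$, then $J_\theta(\tau)\ll|\tau|^{-\frac{n-1}2}\log(2+|\tau|)$ for all $\tau\ne0$, uniformly in $s$.
\item If $\delta>0$ is fixed and $|\eta|\kappa^2\ge|\eta|^\delta$, then
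\[
\widehat{\one}_K(\eta)=a_0(\eta)e(-h(\eta))+\overline{a_0(-\eta)}\,e(h(-\eta))+O\big(|\eta|^{-\frac{n+1}2-\frac\delta3}\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) By the divergence theorem,
\[
\widehat{\one}_K(\eta)=\frac i{2\pi|\eta|}\int_{\partial K}(\nu\cdot\theta)\,e(-y\cdot\eta)\,dS(y).
\]
The error in (1) is this integral with the extra factor $1-\chi(d_\theta/s)-\chi(d_{-\theta}/s)$. By \eqref{depth}, the tangential part $\theta^\top=\theta-(\theta\cdot\nu)\nu$ has length $\gg\sqrt s$ on the support of that factor. The tangent field $Z=\theta^\top/|\theta^\top|^2$ satisfies $Z(y\cdot\theta)=1$.

Put $\mu=\min(\kappa,\sqrt s)$ and work in local graph coordinates. The derivatives of $\nu$ of order $j\ge1$ are $O(\kappa^{1-j})=O(\sqrt s\,\mu^{-j})$, so those of $Z$ are $O(s^{-1/2}\mu^{-j})$. Where $d_{\pm\theta}\ll s$, its derivatives of order $j$ are $O(s\mu^{-j})$. Hence the derivatives of order $j$ of the whole amplitude, including the area element, are $O(\mu^{-j})$. Each integration by parts along $Z$ therefore gains a factor $(|\eta|\sqrt s\,\mu)^{-1}$.

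(2) Let $S(t)$ be the $(n-1)$-dimensional volume of the section of $K$ at depth $t$. The divergence theorem gives
\[
|J_\theta(\tau)|=\Big|\int_0^\infty\chi(t/s)S'(t)e(\tau t)\,dt\Big|.
\]
By Brunn's theorem, $f=S^{1/(n-1)}$ is concave on its support, and $f(t)\ll\sqrt t$ by \eqref{depth}. So $f'$ is monotone, and $f'(t)\ll t^{-1/2}$ for small $t$. It follows that the supremum and the total variation of $\chi(\cdot/s)S'$ on $[t,2t]$ are $O(t^{(n-3)/2})$.

The range $t\le1/|\tau|$ thus contributes $O(|\tau|^{-(n-1)/2})$. There remain $O(\log(2+|\tau|))$ dyadic intervals. After one integration by parts, each contributes $O(|\tau|^{-1}t^{(n-3)/2})$. This is $O(|\tau|^{-(n-1)/2})$ because $n\le3$.

(3) We may assume that $|\eta|$ is large. Take $s=|\eta|^{-1+\delta/(3n+6)}$. Then $\sqrt s\le\kappa$, and the error in (1) decays faster than any power of $|\eta|$. Write the cap as a graph over the tangent plane at $y_\theta$, with coordinate $z$. Then $(\nu\cdot\theta)\,dS=dz$ and
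\[
d_\theta=\tfrac12Q(z)+O(|z|^3/\kappa),\qquad\det Q=\mathcal K(\eta).
\]
Replacing $d_\theta$ by $\frac12Q$, in both the phase and the cutoff, changes $J_\theta(|\eta|)$ by
\[
O\big(s^{\frac{n-1}2}|\eta|s^{3/2}\kappa^{-1}\big)=O\big(|\eta|^{-\frac{n-1}2-\frac\delta3}\big).
\]
Up to a relative error $O_B((|\eta|s)^{-B})$, what remains is the Fresnel integral
\[
e(-h(\eta))\int_{\R^{n-1}}e\big(\tfrac12|\eta|Q(z)\big)\,dz
=e\Big(\frac{n-1}8-h(\eta)\Big)\mathcal K(\eta)^{-1/2}|\eta|^{-\frac{n-1}2}.\qedhere
\]
\end{proof}

\subsection{Smoothing and Dyadic Decomposition}\label{smoothing}

Let $K$ be as in Theorem \ref{upper}, let $X$ be large and let $\eps$ be small. Put
\[
N_1=X^{n-1-\alpha_n},\qquad\kappa=(XN_1)^{-1/2}.
\]
Fix an even smooth function $\zeta\ge0$ of integral one, supported in the unit ball, and write $\zeta_t(y)=t^{-n}\zeta(y/t)$.

If $n\ge4$, set $K'=K$. If $n\le3$, let $\rho$ be the square of the gauge function of $K$. It is convex, and it is $C^2$ with positive definite Hessian away from the origin. Set $K'=\{\rho*\zeta_\kappa\le1\}$. Near $\partial K$ we have $\rho*\zeta_\kappa=\rho+O(\kappa^2)$ and $D^2(\rho*\zeta_\kappa)=(D^2\rho)*\zeta_\kappa$. So $K'$ is $\kappa$-regular, and its Hausdorff distance from $K$ is $O(\kappa^2)$.

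\begin{lem}\label{reduction}
To prove \eqref{maximal}, it suffices to show that $\|\Delta_N\|_*\ll X^{\alpha_n+O(\eps)}$ for $1\le N\le2N_1$, where
\[
\Delta_N(R,x)=\sum_{\xi\in\Z^n}\beta(\xi/N)\,R^n\widehat{\one}_{K'}(R\xi)\,e(\xi\cdot x)
\]
and $\beta$ ranges over a bounded set of smooth functions supported where $q\asymp1$ and $|\xi'|\ll1$.
\end{lem}

\begin{proof}
Let $t=X^\eps/N_1$. For $X\le R\le2X$, the Hausdorff distance between $RK$ and $RK'$ is $O(1/N_1)$. Hence
\[
\one_{(R-Ct)K'}*\zeta_t\le\one_{RK}\le\one_{(R+Ct)K'}*\zeta_t.
\]
The integrals of these three functions differ by $O(X^{n-1}t)=O(X^{\alpha_n+\eps})$. By Poisson summation, the supremum in \eqref{maximal} is therefore at most
\[
\sup_{X/2\le R\le3X}\Big|\sum_{\xi\ne0}\widehat\zeta(t\xi)R^n\widehat{\one}_{K'}(R\xi)e(\xi\cdot x)\Big|+O(X^{\alpha_n+\eps}).
\]
The terms with $|\xi|>N_1$ contribute $O(1)$, by the rapid decay of $\widehat\zeta$. A smooth partition of unity divides the others into $O(\log X)$ sums, in each of which $|\xi|\asymp N$ and one coordinate has a fixed sign and size $\asymp N$. A signed permutation of the coordinates, which preserves $\Z^n$ and the hypotheses on $K$, brings each sum to the stated form.
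\end{proof}

\section{Low and High Frequency Contributions}

In this section we prove Theorem \ref{upper} by estimating $\Delta_N$ in three cases:
\begin{enumerate}
\item $n\le3$, for all $N\le2N_1$;
\item $n\ge4$ and $N\le N_*$;
\item $n\ge4$ and $N>N_*$.
\end{enumerate}
Here and below,
\[
N_0=X^{\frac{n-1}{n^2+1}},\qquad N_*=X^{\frac{n-1}{n+1}},\qquad T=XN,\qquad A=X^{\frac{n-1}2}N^{-\frac{n+1}2}.
\]
Comparing exponents, one finds that
\begin{equation}\label{numerology}
AN^n=X^{\alpha_n}\Big(\frac N{N_0}\Big)^{\frac{n-1}2},\qquad
T^{1/p}AN^{n/2}=X^{\alpha_n}\Big(\frac{N_0}N\Big)^{\frac1{n+1}}.
\end{equation}

\subsection{A Basic Lemma}

\begin{lem}\label{basic}
Let $u$ be a wave of frequency $N\le2N_1$ and width $b$, where $Tb^2\ge1$ and $m=N^nb^{n-1}\ge1$. Suppose that $G_\xi(R)\ll X^\eps A(1+|R|/X)^C$ for all $\xi$ and all real $R$. Then
\[
\|u\|_*\ll X^{\alpha_n+O(\eps)}\min\bigg\{\Big(\frac N{N_0}\Big)^{\frac{n-1}2},\ \Big(\frac{mN_0}N\Big)^{\frac1{n+1}}\bigg\}.
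\]
\end{lem}

\begin{proof}
The first bound is the triangle inequality together with \eqref{numerology}. For the second, assign each frequency to a point $\omega\in\Omega_b$ nearest to $\xi'/q$, and write $u=\sum u_\omega$ accordingly. The sum $u_\omega$ has at most $V_\omega=V_\omega(N,b)$ terms. By the Hausdorff--Young inequality, Proposition \ref{max} applies with $U_\omega\ll X^\eps AV_\omega^{1-1/p}$. H\"older's inequality and Lemma \ref{box} give
\[
\sum_\omega V_\omega^{2-2/p}\ll b^{1-n}m^{2-2/p}\log X=N^nm^{\frac2{n+1}}\log X.
\]
Thus $\|u\|_*\ll X^{O(\eps)}T^{1/p}AN^{n/2}m^{1/(n+1)}$, and we use \eqref{numerology} again.
\end{proof}

\subsection{Dimensions Two and Three}

\begin{prop}\label{small}
If $n\le3$, then $\|\Delta_N\|_*\ll X^{\alpha_n+O(\eps)}$ for $1\le N\le2N_1$.
\end{prop}

\begin{proof}
We have $N_1=X^{2/5}$ for $n=2$ and $N_1=X^{4/5}$ for $n=3$. In both cases $N_0=X^{1/5}$. Define $s$ and $b$ by
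\[
\sqrt s=\frac{X^\eps}{T\kappa}=\frac{X^\eps}N\Big(\frac{N_1}X\Big)^{1/2},\qquad b=\max\big(N^{-\frac n{n-1}},\sqrt s\big).
\]
Then $s=o(1)$. Since $T\kappa^2=N/N_1\le2$, we also have $\sqrt s\ge\kappa$ and $Ts\ge1$.

Apply Proposition \ref{ft}(1) to $K'$. The error is $O_B(X^{-\eps B})$ for each frequency, and so contributes $O(1)$ to $\Delta_N$. The sum involving $\overline{c_s(-R\xi)}$ becomes, after conjugation and reflection, a sum of the same type as the one involving $c_s(R\xi)$. It is enough to treat the latter. Its coefficients are
\[
G_\xi(R)=\frac{i\beta(\xi/N)}{2\pi|\xi|}\,R^{n-1}J_{\xi/|\xi|}(R|\xi|),
\]
and we use this formula for all real $R$. By Proposition \ref{ft}(2),
\[
G_\xi(R)\ll A(1+|R|/X)^n\log X.
\]
The frequencies $\lambda=y\cdot\xi$ occurring in $G_\xi$ satisfy
\[
\lambda=h_{K'}(\xi)+O(Ns)=h_K(\xi)+O(Ns).
\]
So we have a wave of width $b$ for the fixed body $K$, and Lemma \ref{basic} applies.

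If $N\le N_0$, the first bound of that lemma suffices. If $N>N_0$, we use the second bound and
\[
\frac mN=\max\bigg\{\frac1N,\ X^{(n-1)\eps}\Big(\frac{N_1}X\Big)^{\frac{n-1}2}\bigg\}.
\]
The quantity $(N_1/X)^{(n-1)/2}$ equals $X^{-3/10}$ for $n=2$ and $X^{-1/5}$ for $n=3$. Hence $mN_0/N\le X^{2\eps}$.
\end{proof}

\subsection{Smooth Bodies}

\begin{prop}\label{large}
If $n\ge4$, then $\|\Delta_N\|_*\ll X^{\alpha_n+O(\eps)}$ for $1\le N\le2N_1$.
\end{prop}

We insert \eqref{expansion} with $J=n$. The error contributes $O(1)$. By the homogeneity of the $a_j$, it remains to estimate sums
\[
u(R,x)=A\Big(\frac RX\Big)^{n-1}\sum_\xi\beta(\xi/N)\,e\big(\xi\cdot x-Rh(\xi)\big),
\]
with new functions $\beta$ of the same kind. The factor $(R/X)^{n-1}$ is harmless for $R\asymp X$. We include it to suppress the focusing at $R=0$.

If $N\le N_*$, take $b=N^{-n/(n-1)}$. Then $Tb^2\ge1$ and $m=1$, so Lemma \ref{basic} gives the required bound.

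Suppose now that $N>N_*$, and take $b=X^{-n/(n+1)}$. Then
\begin{equation}\label{bstar}
N_*^nb^{n-1}=1,\qquad XN_*b^2=1,\qquad N_*b\le NT^{-1/2}.
\end{equation}
Let $\psi$ be a smooth function, supported in $[-1,1]^{n-1}$, whose integer translates sum to one. Define $u_\omega$ by inserting the factor $\psi((\xi'/q-\omega)/b)$ in $u$.

\begin{lem}\label{sup}
For all real $R$ and all $x$,
\[
u_\omega(R,x)\ll V_\omega(N_*,b)(1+|R|/X)^C.
\]
\end{lem}

\begin{proof}
We may assume that $R\ne0$. By Poisson summation, $u_\omega(R,x)=\sum_{l\in\Z^n}F(x+l)$, where
\[
F(y)=A\Big(\frac RX\Big)^{n-1}\int\beta(\xi/N)\,\psi\Big(\frac{\xi'/q-\omega}b\Big)e\big(\xi\cdot y-Rh(\xi)\big)\,d\xi.
\]
Following Seeger, Sogge and Stein \cite{SSS}, split $F=\sum_vF_v$ by inserting $\psi(T^{1/2}(\xi'/q-v))$, where $v\in T^{-1/2}\Z^{n-1}$. Since $T^{-1/2}\le b$, only points with $|v-\omega|\ll b$ occur.

In $F_v$ substitute $\xi=N(tv+T^{-1/2}z,\,t)$. The Jacobian is $A^{-1}$, and the amplitude has bounded support and bounded derivatives in $(z,t)$. The function $R\big(h(\xi)-\nabla h(v,1)\cdot\xi\big)$ and all its derivatives in $(z,t)$ are $O(|R|/X)$. Put
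\[
Y=y-R\nabla h(v,1),\qquad\lambda_v=N|Y\cdot(v,1)|+NT^{-1/2}|Y'|,
\]
where $Y'$ denotes the first $n-1$ coordinates of $Y$. Integration by parts gives
\[
F_v(y)\ll|R/X|^{n-1}(1+|R|/X)^{2n+1}(1+\lambda_v)^{-2n-1}.
\]
We have $Y'=y'-R\nabla\varphi(v)$, and the points $NT^{-1/2}R\nabla\varphi(v)$ are $\gg|R|/X$ apart. Hence
\[
\sum_v(1+\lambda_v)^{-n}\ll(1+X/|R|)^{n-1}.
\]

Now introduce the norm $\|Y\|_\omega=N_*|Y\cdot(\omega,1)|+N_*b|Y'|$. The vector $\nabla h(v,1)-\nabla h(\omega,1)$ has length $O(b)$, and its scalar product with $(\omega,1)$ is $O(b^2)$. With \eqref{bstar}, this gives
\[
\|y-R\nabla h(\omega,1)\|_\omega\ll\lambda_v+|R|/X.
\]
The last three estimates together show that
\begin{equation}\label{kernel}
F(y)\ll(1+|R|/X)^C\big(1+\|y-R\nabla h(\omega,1)\|_\omega\big)^{-n-1}.
\end{equation}

The indicator function of the unit ball of $\|\cdot\|_\omega$ is at most
\[
w\big(N_*Y\cdot(\omega,1)\big)^2\prod_{i<n}w(N_*bY_i)^2.
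\]
By \eqref{bstar}, the Fourier transform of this majorant is $O(1)$. It is supported in the box which defines $V_\omega(N_*,b)$. So, by Poisson summation, every translate of the unit ball contains $O(V_\omega(N_*,b))$ lattice points. Summing \eqref{kernel} over $x+\Z^n$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Only the case $N>N_*$ remains. Let $n_\omega$ be the number of frequencies of $u_\omega$, so that $\sum n_\omega\ll N^n$. Interpolating between Parseval's identity and Lemma \ref{sup}, we may apply Proposition \ref{max} with
\[
U_\omega\ll(A^2n_\omega)^{1/p}\,V_\omega(N_*,b)^{1-2/p}.
\]
By H\"older's inequality and Lemma \ref{box} with $m=1$,
\[
\sum_\omega U_\omega^2\ll\Big(\frac{X^{n-1}}N\Big)^{2/p}\big(N_*^n\log X\big)^{\frac2{n+1}}.
\]
Therefore
\[
\|u\|_*\ll X^{\frac np+O(\eps)}N_*^{\frac n{n+1}}=X^{\frac{n(n-1)(n+3)}{2(n+1)^2}+O(\eps)}.
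\]
This is $O(X^{\alpha_n+O(\eps)})$, because $(n+3)(n^2+1)\le(n+1)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Lemma \ref{reduction} and Propositions \ref{small} and \ref{large} give \eqref{maximal}. By Chebyshev's inequality, the supremum in \eqref{maximal} exceeds $X^{\alpha_n+2\eps}$ only on a set of measure $O(X^{-p\eps})$. These measures are summable over $X=2^j$, and the Borel--Cantelli lemma gives the almost everywhere bound.
\end{proof}

\section{Main Term From Resonant Frequencies}

We now prove Theorem \ref{lower}. To detect a large remainder at a prescribed point $x$, we average over a short interval of radii.

\subsection{Bodies of Finite Smoothness}

Fix $g\in C_c^\infty(\R)$ such that
\[
\gamma:=\int_0^\infty\Big(e\Big(\frac{n+1}8\Big)\widehat g(\lambda)+e\Big(-\frac{n+1}8\Big)\widehat g(-\lambda)\Big)\lambda^{\frac{n-3}2}\,d\lambda\ne0.
\]
Such a $g$ exists because the right side defines a nonzero tempered distribution. Put
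\[
I_{K,N}(R_1,x)=\int\Delta_K(R_1+t/N,x)\,g(t)\,dt.
\]
The contribution of each point of $\Z^n+x$ to this integral is a Lipschitz function of its gauge. So for fixed $N$ and bounded $R_1$, the integral is continuous in $x$, and it is continuous in $K$ for the Hausdorff metric, uniformly in $x$ and $R_1$.

\begin{prop}\label{step}
Let $k\ge2$ and $K=\{\rho\le1\}$, where $\rho$ is smooth, $D^2\rho\ge I$ and $\rho(0)<1$. For large $N$ there are a smooth function $\rho_N$ and a number $X$, with
\[
\|\rho_N-\rho\|_{C^k(\R^n)}=o(1),\qquad X=N^{n-1+\frac{kn}{n-1}+o(1)},
\]
such that $K_N=\{\rho_N\le1\}$ has the following property. For every $x\in\T^n$ there is an $R_1\in[X,2X]$ with
\[
|I_{K_N,N}(R_1,x)|\gg_\rho(XN)^{\frac{n-1}2}=X^{\alpha_{n,k}+o(1)}.
\]
\end{prop}

We first need to know that most rational directions are well separated.

\begin{lem}\label{pairs}
Let $\vartheta$ be small. The number of linearly independent pairs $\xi,\eta\in\Z^n$, of length at most $M$, which make an angle at most $\vartheta$ is $O(M^{2n}\vartheta^{n-1})$.
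\end{lem}

\begin{proof}
We may assume that the last coordinate of $\xi$ is the largest in absolute value. Then $\xi_n\eta_n\ne0$. Fix $\xi_n$ and $\eta_n$, and let $d$ be their greatest common divisor. The integers $\xi_i\eta_n-\eta_i\xi_n$, for $i<n$, are multiples of $d$ of size $O(M^2\vartheta)$, and they are not all zero. So $d\ll M^2\vartheta$, and each of them has $O(M^2\vartheta/d)$ possible values. Each value arises from $O(d)$ pairs $(\xi_i,\eta_i)$ with $|\xi_i|\le|\xi_n|$. The total is $O(M^2(M^2\vartheta)^{n-1})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Put $\ell=\log N$ and
\[
\vartheta=N^{-\frac n{n-1}}\ell^{-10},\qquad r=\frac\vartheta\ell,\qquad R_0=\frac{\ell^3}{Nr^k},\qquad L=\lceil N\ell^2\rceil,\qquad X=L^nR_0.
\]
Let $a=(L^{-1},L^{-2},\ldots,L^{-n})$. Call $\xi\in\Z^n$ \emph{good} if the following hold:
\begin{itemize}
\item $0<|\xi|\le N\ell$;
\item the primitive vector in the direction of $\xi$ has length at least $N\ell^{-2}$;
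\item no integer vector of length at most $N\ell$ outside $\R\xi$ makes an angle at most $\vartheta$ with $\xi$.
\end{itemize}
By Lemma \ref{pairs}, the number of vectors of length at most $N\ell$ which are not good is
\begin{equation}\label{bad}
\ll N\ell\,(N\ell^{-2})^{n-1}+(N\ell)^{2n}\vartheta^{n-1}=o(N^n).
\end{equation}

\emph{The perturbation.} For each good primitive $\xi$, let $y_\xi\in\partial K$ be the point with outer normal $\xi/|\xi|$. These points are $\gg\vartheta$ apart. Choose $v_\xi\in\R\xi$ such that
\[
R_0\big(h_K(\xi)+v_\xi\cdot\xi\big)\equiv a\cdot\xi\pmod1,\qquad|v_\xi|\le\frac1{R_0|\xi|}\le\frac{r^k}\ell.
\]
Define
\[
\Psi(y)=\sum_\xi v_\xi\,\chi(|y-y_\xi|/r),\qquad\rho_N(y)=\rho(y-\Psi(y)).
\]
The summands have disjoint supports, so the derivatives of $\Psi$ of order $j$ are $O(r^{k-j}/\ell)$. Hence $\rho_N-\rho\to0$ in $C^k$, and $K_N$ is $r$-regular. In particular, the support function and the curvature of $K_N$ converge uniformly on the unit sphere to those of $K$.

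Near $y_\xi+v_\xi$, the body $K_N$ coincides with $K+v_\xi$. Therefore $h_{K_N}(\xi)=h_K(\xi)+v_\xi\cdot\xi$. From now on $h$ and $\mathcal K$ refer to $K_N$. By homogeneity,
\[
R_0h(\xi)\equiv a\cdot\xi\pmod1\qquad\text{for every good }\xi.
\]
Given $x$, we can choose the base $L$ digits of an integer $j\in[L^n,2L^n)$ so that $ja\equiv x+O(1/L)$ modulo $\Z^n$. With $R_1=jR_0$ we then have
\begin{equation}\label{phase}
z_\xi:=e\big(\xi\cdot x-R_1h(\xi)\big)=1+O(1/\ell)\qquad\text{for every good }\xi.
\end{equation}

\emph{The Fourier expansion.} For $\xi\ne0$, the Fourier coefficient of $I_{K_N,N}(R_1,\cdot)$ is
\[
\int R^n\widehat{\one}_{K_N}(R\xi)\,g(t)\,dt,\qquad R=R_1+t/N.
\]
Note that $Xr^2\ge N^{n-1}$ and $X=N^{O(1)}$.

For $|\xi|>N^{1+\eps}$ we use Proposition \ref{ft}(1) with a small constant $s$. On the two caps we have $|y\cdot\xi|\gg|\xi|$, since the origin is interior to $K$. Integration by parts in $t$ then shows that the coefficient is $O_B(X^n(|\xi|/N)^{-B})$. So the Fourier series converges absolutely, it represents $I_{K_N,N}(R_1,\cdot)$ at every point, and these frequencies contribute $O(1)$.

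For $|\xi|\le N^{1+\eps}$, Proposition \ref{ft}(3) applies with some $\delta=\delta(n,k)>0$. Its error terms, and the error in replacing $R^{(n-1)/2}$ by $R_1^{(n-1)/2}$, contribute
\[
O\big(X^{\frac{n-1}2-\frac\delta3}N^{(1+\eps)\frac{n-1}2}\big)=o\big((XN)^{\frac{n-1}2}\big)
\]
when $\eps$ is small. We replace $\xi$ by $-\xi$ in the second main term and write $c=e(\frac{n+1}8)$. Up to an error $o((XN)^{(n-1)/2})$, the value $I_{K_N,N}(R_1,x)$ is then
\[
\frac{R_1^{\frac{n-1}2}}{2\pi}\sum_{0<|\xi|\le N^{1+\eps}}\frac{c\,z_\xi\,\widehat g(h(\xi)/N)+\overline{c\,z_\xi}\;\widehat g(-h(\xi)/N)}{\mathcal K(\xi)^{1/2}\,|\xi|^{\frac{n+1}2}}.
\]

\emph{The main term.} The terms with $|\xi|>N\ell$ contribute $o(N^{(n-1)/2})$ to the sum, by the decay of $\widehat g$. So do the vectors counted in \eqref{bad}, because the sum of $|\xi|^{-(n+1)/2}$ over any $M^n$ nonzero lattice points is $O(M^{(n-1)/2})$. In view of \eqref{phase}, we may therefore replace every $z_\xi$ by $1$. What is left is a Riemann sum, which we evaluate in polar coordinates. This gives
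\[
I_{K_N,N}(R_1,x)=\frac{(R_1N)^{\frac{n-1}2}}{2\pi}\bigg(\gamma\int_{S^{n-1}}\mathcal K(\theta)^{-\frac12}h(\theta)^{-\frac{n-1}2}\,d\theta+o(1)\bigg),
\]
uniformly in $x$. The integral is $\asymp1$ and $\gamma\ne0$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}(1)]
Start with $\rho(y)=|y|^2$ and apply Proposition \ref{step} repeatedly. At the $j$-th step, choose $N=N^{(j)}$ so large that the corresponding $X_j$ exceeds $j$ and the lower bound exceeds $2X_j^{\alpha_{n,k}-1/j}$.

Each perturbation can be made as small in $C^k$ as we please. We may thus arrange that the defining functions converge in $C^k$, that their Hessians stay above $I$, and that their values at the origin stay below $1/2$. By the continuity noted above, we may also arrange that all the steps after the $j$-th together change the $j$-th integrals by at most $1$.

The limit function defines a $C^k_+$ body $K$. For every $x$ and every large $j$ there is an $R_1\in[X_j,2X_j]$ with $|I_{K,N^{(j)}}(R_1,x)|\ge X_j^{\alpha_{n,k}-1/j}$. Hence $|\Delta_K(R,x)|\gg X_j^{\alpha_{n,k}-1/j}$ for some $R=R_1+O(1)$.
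\end{proof}

\subsection{Balls}

For a ball no perturbation is needed, because many frequencies have the same length.

\begin{proof}[Proof of Theorem \ref{lower}(2)]
We restrict $a$ to a compact subset of the open unit ball. The support function of $B_a$ is $|\xi|+a\cdot\xi\asymp|\xi|$. Fix $0<\eps<1$, let $N$ be large, and put $X=N^{n+1+\eps}$.

This time let $g$ be a nonzero Schwartz function such that $\widehat g$ is nonnegative and supported in $[1,2]$. Define the trigonometric polynomial
\[
F_a(R,y)=\sum_{\xi\ne0}|\xi|^{-\frac{n+1}2}\,\widehat g\Big(\frac{|\xi|+a\cdot\xi}N\Big)e\big(\xi\cdot y-R|\xi|\big).
\]
For $R_1\asymp X$ we claim that
\begin{equation}\label{ballavg}
\int\Delta_{B_a}(R_1+t/N,x)\,g(t)\chi(t/N)\,dt=c_nR_1^{\frac{n-1}2}\big(F_a(R_1,x-R_1a)+O(1)\big),
\end{equation}
where $c_n=e(\frac{n+1}8)/2\pi$. To see this, insert \eqref{expansion} with $J=n$ in the Fourier series. The frequencies $|\xi|\ge CN$ are negligible because of the support of $\widehat g$. For the others, we drop the lower order terms and the cutoff $\chi$, and replace $R^{(n-1)/2}$ by $R_1^{(n-1)/2}$. This costs $O(N^{(n-1)/2}/X)=O(1)$ inside the bracket. The conjugate main terms vanish because $\widehat g=0$ on the negative axis.

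Fix a centre $a_0$. Grouping the frequencies by length gives
\[
F_{a_0}(R,0)=\sum_{l\ll N^2}w_l\,e(-R\sqrt l),\qquad w_l\ge0,\qquad\sum_lw_l\asymp N^{\frac{n-1}2}.
\]
By Cauchy's inequality, $\sum w_l^2\gg N^{n-3}$. The numbers $\sqrt l$ are $\gg1/N$ apart. So by Ingham's inequality \cite{In}, the mean square of $F_{a_0}(\cdot,0)$ over any interval of length $H=CN$ is $\gg\sum w_l^2$.

Put $J=\lfloor N^{n+\eps}\rfloor$. For $1\le j\le J$ we may therefore choose
\[
R_j\in[X+2jH,\,X+(2j+1)H]\qquad\text{with}\qquad|F_{a_0}(R_j,0)|\gg N^{\frac{n-3}2}.
\]
By Bernstein's inequality, $|F_{a_0}(R_j,\cdot)|$ is at least half its maximum on some ball $D_j\subset\T^n$ of radius $c/N$, where $c>0$ is a small constant. Moreover $F_a-F_{a_0}\ll|a-a_0|N^{(n-1)/2}$. Let $Q$ be the cube of side $c/N$ centred at $a_0$. If $c$ is small enough, then
\begin{equation}\label{peak}
|F_a(R_j,y)|\gg N^{\frac{n-3}2}\qquad(a\in Q,\ y\in D_j).
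\end{equation}

Choose $(a,x)$ uniformly in $Q\times\T^n$, and let $E_j$ be the event that $x-R_ja\in D_j$. These events have a common probability $\mu\asymp N^{-n}$. The point $x-R_ja$ is uniform on $\T^n$ and independent of $a$. For $i\ne j$, the point $(R_i-R_j)a$ is uniform on a cube of side $\gg|i-j|$, so its density modulo $\Z^n$ is at most $1+O(1/|i-j|)$. Hence
\[
\mathbb P(E_i\cap E_j)\le\mu^2\big(1+O(1/|i-j|)\big).
\]
By Chebyshev's inequality, the probability that no $E_j$ occurs is
\[
\ll\frac1{J\mu}+\frac{\log J}J\ll N^{-\eps}.
\]

Cover the set of centres by disjoint cubes $Q$, let $N$ run through the powers of two, and apply the Borel--Cantelli lemma. Since $n\ge4$, the lower bound \eqref{peak} dominates the error in \eqref{ballavg}. So for almost every $(a,x)$ and all large such $N$, there is an $R\asymp N^{n+1+\eps}$ with
\[
|\Delta_{B_a}(R,x)|\gg R^{\frac{n-1}2}N^{\frac{n-3}2}.
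\]
Letting $\eps\to0$ along a sequence, and exhausting the open unit ball by compact sets, we obtain
\[
\alpha(B_a,x)\ge\frac{n-1}2+\frac{n-3}{2(n+1)}=\frac n2-\frac2{n+1}.\qedhere
\]
\end{proof}

\end{document}
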